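\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\title[The dimension of eigenvarieties]
{On the dimension of eigenvarieties for Shimura varieties of PEL type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand\bA{\mathbb A}
\newcommand\bG{\mathbb G}
\newcommand\bF{\mathbf F}
\newcommand\bQ{\mathbf Q}
\newcommand\bT{\mathbf T}
\newcommand\bZ{\mathbf Z}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\sE{\mathscr E}
\newcommand\sW{\mathscr W}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ad}{\mathrm{ad}}

\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
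\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\defect}{def}

\begin{document}

\begin{abstract}
We construct a single Hecke operator that annihilates the $p$-adic cohomology of a Shimura variety of PEL type below the middle degree, for all levels and all coefficient modules at $p$. This proves Urban's conjecture on the dimension of eigenvarieties of symplectic and unitary similitude groups at every interior point with irreducible Galois representation, with no condition on the weight, the slope, or the residual representation.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{A uniform annihilator}
Let $(G,X)$ be the Shimura datum attached to a PEL datum of type A or C, and let $\mu$ be its cocharacter. For a neat level $K\subset G(\bA_f)$, let $S_K$ be the complex Shimura variety, and let $d$ be its dimension. We assume that the boundary of the minimal compactification is empty or has codimension at least $2$.

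Fix a prime $p$. We call an odd prime $q\neq p$ \emph{good} if the PEL datum is unramified at $q$ and $G_{\bQ_q}$ is split. For such $q$, take $K_q$ hyperspecial and put $H_q:=\bZ_p[K_q\backslash G(\bQ_q)/K_q]$. Once $q^{1/2}$ is chosen, a character $H_q\to\ov{\bQ}_p$ is the same as a Satake parameter $s\in\wh{T}(\ov{\bQ}_p)/W$, where $\wh{T}\subset\wh{G}$ is a maximal torus and $W$ is the Weyl group.

We normalize $\mu$ so that the Newton strata at $q$ are indexed by $B(G_{\bQ_q},\mu)$. Each element $b$ has a dominant Newton point $\nu_b\in X^*(\wh{T})_{\bQ}$ and a Rapoport-Zink space of level $K_q$, with geometric generic fiber $\cM_b$. The ordinary element is denoted by $b_0$. Write $\xi\mapsto\xi^{\ad}$ for the $W$-equivariant projection of $X^*(\wh{T})_{\bQ}$ onto the span of the roots of $\wh{G}$. Fix an even integer $N>0$ such that every $N\nu_b$ is integral and such that $N\mu^{\ad}$ and every $N\nu_b^{\ad}$ lie in the root lattice. Put
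\[
\Xi:=\{N(\alpha\mu^{\ad}+\beta\nu_b^{\ad})\},
\]
where $b\neq b_0$ and $\alpha,\beta$ run through the automorphisms of the root system of $\wh{G}$. This is a finite set of characters of $\wh{T}$, independent of $q$. We call $s$ \emph{degenerate} if $\chi(s)/q^j$ is a root of unity for some $\chi\in\Xi$ and some integer $1\leq j\leq N\dim G$. For instance, a parameter that becomes tempered under an isomorphism $\ov{\bQ}_p\cong\mathbf C$ is nondegenerate.

\begin{thm}\label{local}
Let $q$ be good and $b\neq b_0$. There is an element $\Delta_b\in H_q$, nonzero at every nondegenerate parameter, that annihilates $H^i_c(\cM_b,\bZ/p^n)$ for all $i$ and $n$.
\end{thm}

\begin{thm}\label{global}
Let $q$ be good. There is an element $\Delta\in H_q$, nonzero at every nondegenerate parameter, such that
\[
\Delta\cdot H^i(S_K,D)=0\quad(i<d),\qquad \Delta\cdot H^i_c(S_K,D)=0\quad(i>d)
\]
for every neat level $K=K^{pq}K_pK_q$ and every $\bZ_p[\![K_p]\!]$-module $D$.
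\end{thm}

Vanishing in these degrees after localizing at a generic \emph{residual} eigensystem was found by Caraiani-Scholze \cite{CS1,CS2}, and extended in \cite{Ko1,HL,YZ}, among other works. We use Koshikawa's method \cite{Ko1} of removing the non-ordinary strata by means of the excursion operators of Fargues-Scholze \cite{FS}, as well as his congruence relation \cite{Ko2}. The closest precedent of Theorem \ref{global} is \cite[\S2]{AHTW}, where the same method gives a quantitative form of the theorem of \cite{CS2} on quasi-split unitary groups. Both \cite{Ko1} and \cite{AHTW} use the local Langlands correspondence for inner forms of general linear groups. We replace it by a bound on Frobenius weights, which is available for symplectic groups of any rank as well.

\subsection{Application to eigenvarieties}
Suppose now that $G_{\bQ_p}$ is split. Take $K=K^pI$ neat with $I$ an Iwahori subgroup, and let $\Sigma\ni p$ be a finite set of primes outside which $K$ is hyperspecial. Let $\sE\to\sW$ be the eigenvariety built from overconvergent cohomology in all degrees \cite{Han}. Its points $x$ over a weight $\lambda$ are the finite slope eigensystems occurring in $H^*(S_K,D_\lambda)$, where $D_\lambda$ is the module of distributions of weight $\lambda$. We indicate generalized eigenspaces by a subscript $x$. Let $l(x)$ be the difference between the largest and the smallest $i$ with $H^i(S_K,D_\lambda)_x\neq0$. The following is the part of \cite[5.7.3]{Ur} that concerns dimensions.

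\begin{conj}[Urban]\label{conj}
The irreducible components of $\sE$ through $x$ have dimension $\dim\sW-l(x)$.
\end{conj}

We call $x$ \emph{interior} if $H^*_c(S_K,D_\lambda)_x\to H^*(S_K,D_\lambda)_x$ is an isomorphism; this is automatic if $S_K$ is compact. We call $x$ \emph{nondegenerate} if its Satake parameter is nondegenerate at one good prime $q\notin\Sigma$.

\begin{thm}\label{main}
If $x$ is interior and nondegenerate, then Conjecture \ref{conj} holds at $x$. More precisely, $H^i(S_K,D_\lambda)_x=0$ for $i\neq d$, the sheaf on $\sE$ given by $H^d$ is flat over $\sW$ at $x$, and every irreducible component through $x$ has dimension $\dim\sW$.
\end{thm}

Both hypotheses can be read off from a Galois representation. Let $E/\bQ$ be a finite Galois extension that splits $G$. A place $v$ of $E$ of degree one above a good prime $q\notin\Sigma$ identifies $G_{\bQ_q}$ with $G_E\otimes E_v$, so $x$ has a Satake parameter $s_v$. We say that a continuous homomorphism
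\[
r\colon\Gal(\ov{E}/E)\to\wh{G}_{\ad}(\ov{\bQ}_p)
\]
is \emph{attached to} $x$ if, for almost all such $v$, it is unramified at $v$ and the semisimple part of $r(\Frob_v)$ is conjugate to the image of $s_v$. For $G=\GSp_{2g}$ we may take $E=\bQ$, and $r$ is the standard representation, valued in $\SO_{2g+1}$.

\begin{thm}\label{Galois}
Suppose $r$ is attached to $x$.
\begin{enumerate}
\item If $r$ is irreducible, i.e., its image lies in no proper parabolic subgroup, then $x$ is nondegenerate.
\item If $r$ has Zariski dense image, then $x$ is also interior.
\end{enumerate}
Hence Conjecture \ref{conj} holds at $x$ if $S_K$ is compact and $r$ is irreducible, and for arbitrary $S_K$ if $r$ has Zariski dense image.
\end{thm}

We also obtain families through classical points of critical slope. For a dominant algebraic weight $\lambda$, let $V_\lambda$ be the algebraic representation that is a quotient of $D_\lambda$.

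\begin{cor}\label{classical}
For every nondegenerate finite slope eigensystem $x$, the map
\[
H^d_c(S_K,D_\lambda)_x\to H^d_c(S_K,V_\lambda)_x
\]
is surjective. In particular, suppose $S_K$ is compact, and let $x$ be a finite slope eigensystem in $H^*(S_K,V_\lambda)$ that is tempered at one good prime $q\notin\Sigma$. Then $x$ is a point of $\sE$, and all irreducible components through it have dimension $\dim\sW$.
\end{cor}

Newton proved that $\dim\sW-l(x)$ is a lower bound in Conjecture \ref{conj} \cite[Appendix]{Han}, and Hansen proved the conjecture when $l(x)=0$ \cite[4.5.1]{Han}. So the issue is to control $l(x)$. For interior classical points of regular weight and non-critical slope, this is done by the theory of automorphic forms. For points whose reduction modulo $p$ is generic and does not occur in the boundary, it is done by the torsion vanishing theorems above. Recently, Lan-Pan \cite{LP} obtained vanishing results for rational completed cohomology from geometric Sen theory, and Pan \cite{Pa} studied Hilbert modular varieties below the middle degree. In Theorem \ref{main} the point need not be classical, the weight and the slope are arbitrary, and the reduction of $x$ may be that of the trivial representation.

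We do not settle Conjecture \ref{conj} at degenerate points or at points coming from the boundary. Nor do we treat groups without Shimura varieties, for which see \cite{BGW}.

The idea of the proof is to find two polynomials that annihilate one Frobenius operator $\Phi$ on the cohomology of $\cM_b$. The first has constant coefficients, and comes from the reduction of affine Deligne-Lusztig varieties to classical ones. The second has coefficients in $H_q$, and comes from excursion operators. We take $\Delta_b$ to be their resultant. If $b\neq b_0$, the affine Deligne-Lusztig variety has dimension strictly less than $\langle\rho,\mu-\nu_b\rangle$, and this is why the two polynomials have a common root only at degenerate parameters. Mantovan's formula then leaves only the ordinary stratum, to which Artin vanishing applies. As $\Delta_b$ depends neither on $n$ nor on the level at $p$, the result passes to completed homology, and from there to all coefficient modules.

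\section{Affine Deligne-Lusztig varieties}
Until the end of Section \ref{proof local}, we fix a good prime $q$ and $b\neq b_0$. Put $J:=J_b(\bQ_q)$. Let $\rho$ be half the sum of the positive roots of $G$, so that $d=\langle2\rho,\mu\rangle$, and let $m$ be the number of positive roots. The defect $\defect(b)$ is the $\bQ_q$-rank of $G$ minus that of $J_b$.

The Rapoport-Zink formal scheme is formally smooth of relative dimension $d$, and locally it is the completion of a smooth scheme along a closed subscheme \cite[3.82, 6.23]{RZ}. Its reduced subscheme is a locally finite union of projective varieties, whose perfection is the affine Deligne-Lusztig variety $X_b:=X_\mu(b)$ \cite[\S3]{Zh}. Let $\wt{X}_b$ be the inverse image of $X_b$ in the affine flag variety. It is a finite union of affine Deligne-Lusztig varieties of Iwahori level. The derived group of $G_{\bQ_q}$ is a product of special linear and symplectic groups, so $\wt{X}_b\to X_b$ is the perfection of an iterated projective bundle of relative dimension $m$.

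We use the following known results.

\begin{thm}\label{ADLV}
\begin{enumerate}
\item \textup{(\cite{Ham}, \cite[\S3]{Zh})} We have
\[
\dim X_b=\langle\rho,\mu-\nu_b\rangle-\tfrac12\defect(b).
\]
\item \textup{(\cite[\S4]{He}; see \cite[\S3]{HZZ} for mixed characteristic)} The scheme $\wt{X}_b$ has a finite filtration by closed $J$-stable subsets whose successive differences have the form $J\times^{J'}Y$. Here $J'$ is an open compact subgroup, and, up to perfection, $Y$ is obtained from a classical Deligne-Lusztig variety by successive Zariski locally trivial fibrations with fibers $\bA^1$ or $\bG_m$.
\item \textup{(\cite[\S3]{Lu}, \cite[Chapitre III]{DM})} If a classical Deligne-Lusztig variety is defined over $\bF_{q^f}$, each Frobenius eigenvalue on its compactly supported $\ov{\bQ}_p$-cohomology is a root of unity times an integral power of $q^{f/2}$.
\end{enumerate}
\end{thm}

\begin{lem}\label{defect}
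We have $\defect(b)\geq1$.
\end{lem}

\begin{proof}
Otherwise $J_b$ contains a split maximal torus. After $\sigma$-conjugating $b$, its base change to $\breve{\bQ}_q$ is the standard split torus $T$ of $G$. Then $b\sigma$ normalizes $T$ and acts trivially on $X_*(T)$, so $b\in T(\breve{\bQ}_q)$. Thus $\nu_b$ is an integral dominant cocharacter with $\nu_b\leq\mu$ and with the same image as $\mu$ in $\pi_1(G)$. Since $\mu$ is minuscule, $\nu_b=\mu$ and $b=b_0$.
\end{proof}

Next we define $\Phi$. Choose a decent representative of $b$ and a sufficiently divisible multiple $f$ of $N$. The framing $q$-divisible group then descends to $\bF_{q^f}$ with all its self-quasi-isogenies, and its Frobenius endomorphism is $z^{\pm1}$, where
\[
z:=(f\nu_b)(q)
\]
is central in $J$. This gives a model of the Rapoport-Zink space over $\bZ_{q^f}$ on which $J$ acts. Enlarging $f$, we may assume that the finitely many schemes $Y$ in Theorem \ref{ADLV}(2), together with their fibrations, are defined over $\bF_{q^f}$.

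Let $F$ be a geometric Frobenius element of the Weil group of $\bQ_q$, acting on the cohomology of $\cM_b$ through the Weil descent datum. Let $\Phi$ be the action of its $f$-th power through the model above. By the definition of the Weil descent datum \cite[3.48]{RZ},
\begin{equation}\label{Phi}
\Phi=F^fz^{\pm1}.
\end{equation}
Here and below, the signs written as $\pm$ depend on conventions. The argument works for every choice of them.

\section{Two lemmas on Frobenius}
We begin with the polynomial with constant coefficients.

\begin{lem}\label{geometric}
There are integers $e,c>0$ such that, for
\[
P(t):=\prod_{k=-2m}^{2\dim X_b}\bigl(t^e-q^{ef(d-k/2)}\bigr)^c,
\]
the operator $P(\Phi)$ annihilates $H^i_c(\cM_b,\bZ/p^n)$ for all $i$ and $n$.
\end{lem}

\begin{proof}
Put $\Lambda:=\bZ/p^n$. Let $Y$ be as in Theorem \ref{ADLV}(2). By Theorem \ref{ADLV}(3) and the Leray spectral sequence, the eigenvalues of $\Phi$ on $H^*_c(Y,\ov{\bQ}_p)$ are roots of unity times $q^{fk/2}$ with $k\in\bZ$. We have $0\leq k\leq2\dim Y\leq2\dim X_b+2m$ by \cite[3.3]{De}. Take $e$ divisible by the orders of these roots of unity, and such that $\Phi^e$ and $q^e$ act trivially on the torsion of $H^*_c(Y,\bZ_p)$, for every $Y$. Then
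\[
\Psi:=\prod_{k=0}^{2\dim X_b+2m}(\Phi^e-q^{efk/2})
\]
is nilpotent on the finitely generated $\bZ_p$-module $H^*_c(Y,\bZ_p)$. So a power of $\Psi$ independent of $n$ annihilates $H^*_c(Y,\Lambda)$.

The translates $gY$, for $g\in J/J'$, have proper closures. They form a locally finite family, because $J$ acts properly on the affine flag variety. Hence the cohomology of $\wt{X}_b$ with coefficients in the extension by zero of $\Lambda$ from $J\times^{J'}Y$ is
\[
\prod_{g\in J/J'}H^*_c(gY,\Lambda).
\]
As $\Phi$ commutes with $J$, a power of $\Psi$ independent of $n$ annihilates $H^*(\wt{X}_b,\Lambda)$.

By the projective bundle formula, $H^i(X_b,\Lambda)$ is a quotient of $H^{i+2m}(\wt{X}_b,\Lambda)(m)$. It is therefore annihilated by $\prod_{k=-2m}^{2\dim X_b}(\Phi^e-q^{efk/2})^c$ for some $c$ independent of $n$. The nearby cycles of the Rapoport-Zink formal scheme are trivial by \cite[3.1]{Be}, so $H^i(\cM_b,\Lambda)=H^i(X_b,\Lambda)$. Finally, Poincar\'e duality identifies the Pontryagin dual of $H^i_c(\cM_b,\Lambda)$ with $H^{2d-i}(\cM_b,\Lambda)(d)$. This gives the claim.
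\end{proof}

The second polynomial is
\[
Q(t):=\prod_{\chi\in\Xi}\ \prod_{\epsilon=\pm1}\bigl(t-q^{f(d/2+\epsilon\langle\rho,\nu_b\rangle)}\chi^{f/N}\bigr).
\]
The exponents of $q$ are integers, since $f$ is even and $\langle2\rho,\nu_b\rangle\in\bZ$. So the coefficients of $Q$ are $W$-invariant $\bZ_p$-linear combinations of characters in the root lattice of $\wh{G}$, and the Satake isomorphism lets us regard them as elements of $H_q$.

Put $\cO:=\bZ_p[q^{1/2}]$ and $M:=R\Gamma_c(\cM_b,\cO)$. This complex is bounded, carries commuting actions of $J$, $H_q$ and $F$, and each $H^i(M)$ is a finitely generated smooth representation of $J$ \cite[IX.3.1]{FS}. Let $L$ be an algebraically closed field over $\cO$. By an \emph{eigenquotient} we mean an irreducible quotient $\pi$ of the $J$-representation $H^i(M)\otimes_{\cO}L$ on which $H_q$ and $F$ act by scalars. Let $s\in\wh{T}(L)$ represent its Satake parameter. We need three properties.

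\begin{enumerate}
\item The operator $F$ satisfies the Hecke polynomial of $\mu$ on $H^i(M)$ \cite{Ko2}. Hence $F$ acts on $\pi$ by $q^{d/2}(w\mu)(s)^{\pm1}$ for some $w\in W$.

\item The element $z$ acts on $\pi$ by $q^{\pm f\langle\rho,\nu_b\rangle}(w'f\nu_b)(s)^{\pm1}$ for some $w'\in W$. This follows from the argument of \cite[\S4]{Ko1}, which we repeat. Up to shift and Tate twist, $M$ is the stalk at $b\in\Bun_G$ of a Hecke operator applied to $\cInd_{K_q}^{G(\bQ_q)}\cO$ \cite[IX.3]{FS}. Excursion operators commute with Hecke operators. They act on this compact induction by evaluation at the Satake parameter, by compatibility with parabolic induction and with class field theory for tori \cite[I.9.6]{FS}. So the Fargues-Scholze parameter of $\pi$, pushed forward along the twisted embedding of \cite[IX.7.1, IX.7.2]{FS}, is unramified with Frobenius $s^{\pm1}$. The twist is by $(2\rho-2\rho_{J_b})(q^{1/2})^{\pm1}$, and $\langle\rho_{J_b},\nu_b\rangle=0$. Now use the compatibility of these parameters with central characters \cite[I.9.6]{FS}.

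\item For every $u\in Z(\wh{G})(L)$, there is an eigenquotient with Satake parameter $us$ and with the same eigenvalue of $\Phi$ as $\pi$. Indeed, there is a locally constant map $\kappa\colon\cM_b\to\pi_1(G)$ \cite[3.52]{RZ}. Elements of $J$ and double cosets in $G(\bQ_q)$ translate $\kappa$ by their Kottwitz invariants, up to sign; $F$ translates it by a constant; and $\Phi$ preserves it. View $u$ as a character of $\pi_1(G)$, and precompose the quotient map with multiplication by $u^{\pm1}\circ\kappa$.
\end{enumerate}

\begin{lem}\label{automorphic}
The operator $Q(\Phi)$ is nilpotent on $H^i(M)$ for every $i$.
\end{lem}

\begin{proof}
We first show that $Q(\Phi)$ vanishes on every eigenquotient. Let $s$ be the Satake parameter and $\phi$ the eigenvalue of $\Phi$. By \eqref{Phi} and the three properties, for every $u\in Z(\wh{G})(L)$ one of the finitely many equations
\[
\phi=q^{f(d/2\pm\langle\rho,\nu_b\rangle)}\xi(us),\qquad\xi=f(\pm w\mu\pm w'\nu_b),
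\]
holds. The group $Z(\wh{G})$ is a torus, as the derived group of $G$ is simply connected. So a single equation holds for all $u$. Its character $\xi$ is trivial on $Z(\wh{G})$, whence $\xi=\xi^{\ad}=\chi^{f/N}$ for some $\chi\in\Xi$. Taking $u=1$, we see that $\phi$ is a root of $Q$ evaluated at $s$.

Now suppose that $Q(\Phi)$ is not nilpotent on $H^i(M)$. Since $H^i(M)$ is finitely generated over $J$, the localization $H^i(M)[Q(\Phi)^{-1}]$ is nonzero. It is finitely generated over $A[J]$, where $A$ is the commutative algebra of its endomorphisms generated by $H_q\otimes\cO$, $F^{\pm1}$, $z^{\pm1}$ and $Q(\Phi)^{-1}$. Take a simple quotient. Each element of $A$ acts on it either by zero or invertibly, so it is a vector space over the fraction field of a quotient domain of $A$. Extend scalars to an algebraic closure $L$ of this field and take an irreducible quotient. We obtain an eigenquotient on which $Q(\Phi)$ is invertible, a contradiction.
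\end{proof}

\section{Proof of Theorem \ref{local}}\label{proof local}
By Lemma \ref{automorphic} and the universal coefficient sequence, there is an integer $a>0$ such that $Q(\Phi)^a$ annihilates $H^i_c(\cM_b,\bZ/p^n)$ for all $i$ and $n$. Let $\Delta_b\in H_q$ be the resultant of the monic polynomials $P$ and $Q^a$. It lies in the ideal of $H_q[t]$ that they generate. Together with Lemma \ref{geometric}, this shows that $\Delta_b$ annihilates all these groups.

Suppose $\Delta_b(s)=0$ for some $s\in\wh{T}(\ov{\bQ}_p)$. Then $P$ and $Q$ have a common root at $s$. Hence, for some $\chi\in\Xi$, $\epsilon=\pm1$ and $-2m\leq k\leq2\dim X_b$, the number $\chi(s)/q^j$ is a root of unity, where
\[
j=N\Bigl(\frac d2-\frac k2-\epsilon\langle\rho,\nu_b\rangle\Bigr)\in\bZ.
\]
Recall that $0\leq\langle\rho,\nu_b\rangle\leq\langle\rho,\mu\rangle=d/2$. So $j\leq N(d+m)\leq N\dim G$. By Theorem \ref{ADLV}(1) and Lemma \ref{defect},
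\[
j\geq N\bigl(\langle\rho,\mu-\nu_b\rangle-\dim X_b\bigr)=\frac N2\defect(b)\geq1.
\]
Thus $s$ is degenerate, and Theorem \ref{local} is proved.

Note that $\Xi=-\Xi$, so $\Delta_b$ is invariant under the involution of $H_q$ induced by $g\mapsto g^{-1}$. For this element, we therefore need not distinguish left from right actions, or an operator from its transpose.

\section{Mantovan's formula and completed homology}
We use Mantovan's formula with compact supports. Put $d_b:=\langle2\rho,\nu_b\rangle$.

\begin{thm}[{\cite[1.13, 3.7]{HL}, \cite[\S5]{DvHKZ}}]\label{Mantovan}
Let $q$ be good, let $K=K^qK_q$ be neat, and put $\Lambda:=\bZ/p^n$. Then $R\Gamma_c(S_K,\Lambda)$ has a finite $H_q$-equivariant filtration, indexed by $b\in B(G_{\bQ_q},\mu)$, with graded pieces
\[
V_b\otimes^L_{C_c(J_b(\bQ_q))}R\Gamma_c(\cM_b,\Lambda)[2d_b],
\]
where $V_b$ is a complex of smooth representations of $J_b(\bQ_q)$ with cohomology in degrees $[0,d_b]$.
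\end{thm}

Up to twist by a character, $V_b$ is the cohomology of the partial minimal compactification of the Igusa variety with coefficients in the extension by zero of $\Lambda$. This compactification is affine of dimension $d_b$, and the bound on degrees is Artin vanishing. Hamann-Lee state the result for $\ov{\bF}_p$. Their construction of the filtration uses only excision and base change, and applies equally to $\bZ/p^n$; general coefficients are treated in \cite{DvHKZ}.

\begin{proof}[Proof of Theorem \ref{global}]
Each complex $R\Gamma_c(\cM_b,\Lambda)$ has cohomology in degrees $[0,2d]$. Since $d_{b_0}=d$, the graded piece for $b_0$ lies in degrees at most $d$. For $b\neq b_0$, Theorem \ref{local} shows that $\Delta_b^{2d+1}$ is zero on $R\Gamma_c(\cM_b,\Lambda)$ in the derived category, hence on the graded piece for $b$. Therefore
\[
\Delta':=\prod_{b\neq b_0}\Delta_b^{2d+1}
\]
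annihilates $H^i_c(S_K,\bZ/p^n)$ for $i>d$, for all $n$ and all $K^q$. By Poincar\'e duality, it annihilates $H_i(S_K,\bZ/p^n)$ for $i<d$. So it annihilates the completed homology
\[
\wt{H}_i:=\varprojlim_{K'_p,\,n}H_i(S_{K^pK'_p},\bZ/p^n)\qquad(i<d).
\]

In the PEL case, the tower over $S_K$ is Galois with group $K_p$. A triangulation of the Borel-Serre compactification gives a bounded complex $C_\bullet$ of finite free $\bZ_p[\![K_p]\!]$-modules with homology $\wt{H}_*$, and
\[
H^i(S_K,D)=H^i(\Hom(C_\bullet,D)),\qquad H^{2d-i}_c(S_K,D)=H_i(C_\bullet\otimes D),
\]
where $\Hom$ and $\otimes$ are taken over $\bZ_p[\![K_p]\!]$. A Hecke correspondence at $q$ induces a $\bZ_p[\![K_p]\!]$-linear endomorphism of $C_\bullet$, which gives its action on all these groups. Hence the first quadrant spectral sequences
\[
\Ext^i(\wt{H}_j,D)\Rightarrow H^{i+j}(S_K,D),\qquad\Tor_i(\wt{H}_j,D)\Rightarrow H^{2d-i-j}_c(S_K,D)
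\]
are equivariant for $\Delta'$. In each total degree $i+j<d$ there are at most $d$ terms, and $\Delta'$ annihilates all of them. So we can take $\Delta:=(\Delta')^d$.
\end{proof}

\section{Overconvergent cohomology}
We recall what we need from \cite[\S\S2--4]{Han}. For an affinoid open or a point $\Omega\subset\sW$, let $D_\Omega$ be the Banach $\cO(\Omega)$-module of distributions, for a sufficiently small radius of analyticity. The group $I$ preserves the unit ball $D^\circ_\Omega$ and acts on each $D^\circ_\Omega/p^n$ through a finite quotient. So $D_\Omega$ is a $\bZ_p[\![I]\!]$-module, and Theorem \ref{global} applies to it.

Let $\bT$ be the commutative algebra generated by the spherical Hecke algebras outside $\Sigma$ and the Atkin-Lehner operators at $p$. Let $x$ be a point of weight $\lambda$, and let $k_\lambda$ be the residue field of $\lambda$. There are a connected affinoid neighborhood $\Omega$ of $\lambda$ and a slope $h$ such that the slope $\leq h$ parts
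\[
H^j_\Omega:=H^j(S_K,D_\Omega)_{\leq h}
\]
exist, are finite over $\cO(\Omega)$, and have $x$ in their support. Let $\bT_\Omega$ be the image of $\bT\otimes\cO(\Omega)$ in the endomorphisms of $\bigoplus_jH^j_\Omega$. The affinoid attached to $\bT_\Omega$ is a neighborhood of $x$ in $\sE$. There is a $\bT$-equivariant spectral sequence \cite[3.3.1]{Han}
\begin{equation}\label{Tor}
\Tor^{\cO(\Omega)}_{-i}(H^j_\Omega,k_\lambda)\Rightarrow H^{i+j}(S_K,D_\lambda)_{\leq h}.
\end{equation}
Slope decompositions exist in the same way for compactly supported cohomology and for the cohomology of the Borel-Serre boundary $\partial S_K$. They are induced by continuous projectors on complexes of Banach spaces.

\begin{proof}[Proof of Theorem \ref{main}]
Take a good prime $q\notin\Sigma$ at which $x$ is nondegenerate, and take $\Delta$ as in Theorem \ref{global}. Then $\Delta$ is invertible at $x$. So $H^i(S_K,D_\lambda)_x=0$ for $i<d$, and $H^i_c(S_K,D_\lambda)_x=0$ for $i>d$. As $x$ is interior, $H^*(S_K,D_\lambda)_x$ is concentrated in degree $d$, and $l(x)=0$.

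The rest is the argument of \cite[4.5.1]{Han}. By Theorem \ref{global} again, the localization $H^j_{\Omega,x}$ vanishes for $j<d$. If $j$ is the largest degree with $H^j_{\Omega,x}\neq0$, then \eqref{Tor} and Nakayama's lemma give
\[
H^j(S_K,D_\lambda)_x=H^j_{\Omega,x}\otimes k_\lambda\neq0,
\]
so $j=d$. Thus \eqref{Tor} degenerates at $x$, and
\[
\Tor_1^{\cO(\Omega)}(H^d_{\Omega,x},k_\lambda)=H^{d-1}(S_K,D_\lambda)_x=0.
\]
By the local criterion, $H^d_{\Omega,x}$ is flat over the domain $\cO(\Omega)$. The local ring $\bT_{\Omega,x}$ acts faithfully on it, so it is torsion free over $\cO(\Omega)$. Hence every irreducible component of the affinoid of $\bT_\Omega$ through $x$ is finite and surjective over $\Omega$, and has dimension $\dim\sW$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classical}]
The kernel $D'$ of $D_\lambda\to V_\lambda$ is a $\bZ_p[\![I]\!]$-module. The cokernel of $H^d_c(S_K,D_\lambda)\to H^d_c(S_K,V_\lambda)$ embeds into $H^{d+1}_c(S_K,D')$, so $\Delta$ annihilates it. Passing to slope $\leq h$ parts and localizing at $x$ gives the first claim. In the situation of the second claim, $x$ is nondegenerate, and it occurs in degree $d$ by Theorem \ref{global} applied to $V_\lambda$. So it is a point of $\sE$ by the first claim, and Theorem \ref{main} applies.
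\end{proof}

\section{A lemma on the boundary}
For each conjugacy class of proper rational parabolic subgroups $R\subset G$, choose a Levi subgroup $M_R$ and a nontrivial rational cocharacter $a_R$ of its center that lies in the coroot lattice of $G$. Let $\Xi'\subset X^*(\wh{T})$ be the union of the orbits of the $a_R$ under the automorphisms of the root system. Then
\[
\nabla:=\prod_{\chi\in\Xi'}(\chi-1)
\]
defines a nonzero conjugation invariant function on $\wh{G}_{\ad}$, and an element $\nabla_q\in H_q$ for each good $q$.

\begin{lem}\label{boundary}
Suppose a finite slope eigensystem $x$ occurs in $H^*(\partial S_K,D_\lambda)$. Then $x(\nabla_q)$ tends to $0$ as the good prime $q\notin\Sigma$ tends to $1$ in $\prod_{\ell\in\Sigma}\bZ_\ell^\times$.
\end{lem}

\begin{proof}
Fix $n$ and put $D:=D^\circ_\lambda/p^n$. We claim that there is an integer $C$, depending only on $G$, such that $\nabla_q^C$ annihilates $H^*(\partial S_K,D)$ once $q$ is close enough to $1$.

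We use the usual description of the boundary; see \cite[\S3]{NT}. The stratification of $\partial S_K$ by parabolic subgroups and the Hochschild-Serre spectral sequences for their unipotent radicals give an $H_q$-stable filtration of $H^*(\partial S_K,D)$, of length bounded in terms of $G$. Its graded pieces are subquotients of finite sums of groups of the form
\[
H^i(S^{M_R},H^j(U,D)).
\]
Here $S^{M_R}$ is a locally symmetric space for $M_R$ whose level is hyperspecial outside $\Sigma$, and $U$ is an open compact subgroup of the $\bQ_p$-points of the unipotent radical, acting on $D$ through a conjugate contained in $I$. The algebra $H_q$ acts through the unnormalized Satake map to the Hecke algebra of $M_R$. The image of $\nabla_q$ under this map is divisible by $q^{\pm\langle\rho,a_R\rangle}\tau-1$, where $\tau$ is translation by the central element $a_R(q)\in M_R(\bQ_q)$. We may assume $q\equiv1\bmod p^n$, so it suffices to show that $\tau$ acts trivially.

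The element $a_R(q)$ is rational, central and positive at infinity. If $q$ is close to $1$, its components at the primes other than $q$ lie in the level. Then $\tau$ acts through the action of its component at $p$, or the inverse of it, on the coefficients $H^j(U,D)$. Take an open pro-$p$ subgroup $B\subset a_R(\bZ_p^\times)$ that normalizes $U$ and acts trivially on $D$ and on the finite group $H^*(U,\bF_p)$. Since $U$ acts on $D$ through a finite $p$-group, $D$ has a finite $U$-stable filtration whose graded pieces are $\bF_p$-vector spaces with trivial action. So $B$ acts trivially on the graded pieces of a finite filtration of the $\bZ/p^n$-module $H^j(U,D)$. Hence the open subgroup $B^{p^k}$ acts trivially on $H^j(U,D)$ for large $k$. This proves the claim.

Let $\Gamma$ be the image of $H^*(\partial S_K,D^\circ_\lambda)$ in the finite dimensional space $H^*(\partial S_K,D_\lambda)_{\leq h}$, where $h$ is at least the slope of $x$. It is a lattice, because the slope projector is continuous, and it is stable under $H_q$. The group $\Gamma/p^n$ is a quotient of
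\[
H^*(\partial S_K,D^\circ_\lambda)/p^n\subset H^*(\partial S_K,D).
\]
By the claim, $\nabla_q^C\,\Gamma\subset p^n\Gamma$, and so $|x(\nabla_q)|^C\leq|p|^n$, for all $q$ close enough to $1$. As $n$ is arbitrary, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{Galois}}
The image of $r$ is compact, so it lies in $\wh{G}_{\ad}(k)$ for a finite extension $k/\bQ_p$. Note that almost all primes that split in $E$ are good. We take $\Frob_v$ to be arithmetic Frobenius; the other convention leads to the same argument, since $\Xi$ and $\Xi'$ are stable under $-1$.

We first prove (1). Let $\varepsilon$ be the cyclotomic character. Let $H\subset\wh{G}_{\ad}$ and $\wt{H}\subset\wh{G}_{\ad}\times\bG_m$ be the Zariski closures of the images of $r$ and $(r,\varepsilon)$. Since $H$ lies in no proper parabolic subgroup, it is reductive by the theorem of Borel-Tits, and it has no nontrivial central cocharacter. So every algebraic character of $H$ has finite order. If the kernel of $\wt{H}\to H$ were finite, a power of $\varepsilon$ would factor through an algebraic character of $H$, which is impossible as $\varepsilon$ has infinite order. Therefore $\wt{H}$ contains $\{1\}\times\bG_m$.

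For $\chi\in\Xi$, the numbers $\chi(s_v)$ have degree at most $|W|$ over $k$. There are only finitely many extensions of $k$ of such degree. Let $e$ be a common multiple of the orders of the roots of unity in them. The formula
\[
\Theta(g,t):=\prod_{\chi\in\Xi}\ \prod_{j=1}^{N\dim G}\bigl(\chi(g)^e-t^{ej}\bigr)
\]
defines a conjugation invariant regular function on $\wh{G}_{\ad}\times\bG_m$, and $\Theta(s_v,q)=0$ whenever $s_v$ is degenerate. This function is not identically zero on $\{1\}\times\bG_m$, hence not on $\wt{H}$. So $\Theta\circ(r,\varepsilon)$ is nonzero on a nonempty open subset of $\Gal(\ov{E}/E)$ that is stable under conjugation. By the Chebotarev density theorem, this subset contains $\Frob_v$ for infinitely many places $v$ of degree one. At these places $s_v$ is nondegenerate.

For (2), observe that $\wh{G}_{\ad}$ is its own commutator subgroup. So the image of $\Gal(\ov{E}/E(\mu_\infty))$ is still Zariski dense, and this group contains an element $\gamma$ with $\nabla(r(\gamma))\neq0$. By the Chebotarev density theorem, there are places $v_i$ of degree one, above good primes $q_i\notin\Sigma$, such that $q_i$ tends to $1$ in $\prod_{\ell\in\Sigma}\bZ_\ell^\times$ and
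\[
x(\nabla_{q_i})=\nabla(r(\Frob_{v_i}))\longrightarrow\nabla(r(\gamma))\neq0.
\]
By Lemma \ref{boundary}, $x$ does not occur in $H^*(\partial S_K,D_\lambda)$. Thus $x$ is interior.

The last assertion of Theorem \ref{Galois} now follows from Theorem \ref{main}.

\end{document}
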